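\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{CorC}{Corollary C}
\newtheorem*{Pich}{Pichorides' inequality}
\newtheorem*{Hein}{Hein\"avaara's theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill}$\square$\vskip0.2cm}
\begin{document}

\title[Exact constants in noncommutative $L_p$]{The exact norms of noncommutative martingale transforms and of the Hilbert transform}
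\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents
\addtolength{\parskip}{+1ex}

\section*{Introduction}

Most exact constants in Calder\'on-Zygmund theory come from two theorems. Let $1<p<\infty$ and $p^*=\max\{p,p/(p-1)\}$. Burkholder \cite{Bu1} proved that the best $L_p$ bound for martingale transforms is $p^*-1$. Pichorides \cite{Pi}, and independently Cole, proved that the Hilbert transform has norm $\cot(\pi/2p^*)$. Both operators remain bounded when functions are replaced by operators, and the order of growth of their norms in $p$ is known. To the best of our knowledge the norms themselves have not been determined, even for matrices. For the Hilbert transform the question goes back to the work of Gohberg and Krein on Volterra operators in the 1960's.

In this paper we show that both norms keep their classical values. We prove Burkholder's inequality with constant $p^*-1$ for every filtration of a semifinite von Neumann algebra, and Pichorides' inequality with constant $\cot(\pi/2p^*)$ for functions with values in the Schatten classes.

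\noindent\textbf{1. Terminology.} Let $\M\neq0$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $L_p(\M)$ be the associated noncommutative $L_p$ space. We write $S_p$ for the Schatten class. A filtration is an increasing sequence $(\M_k)_{k\ge0}$ of von Neumann subalgebras on which $\tau$ is semifinite, and $\E_k$ is the trace preserving conditional expectation onto $\M_k$. The martingale differences of $x$ are $dx_0=\E_0x$ and $dx_k=\E_kx-\E_{k-1}x$. Given scalars $\varepsilon=(\varepsilon_0,\dots,\varepsilon_N)$, we set
$$T_\varepsilon x=\sum_{k=0}^N\varepsilon_k\,dx_k.$$
The Hilbert transform, on the line or on the circle, is the Fourier multiplier $H$ with symbol $-i\sgn\xi$. The Riesz transform $R_j$ on $\R^n$ has symbol $-i\xi_j/|\xi|$.

\noindent\textbf{2. Statement of the problem.} Parcet \cite{Pa} proved that Calder\'on-Zygmund operators are of weak type $(1,1)$ on operator-valued functions. He deduced that their completely bounded norms on $L_p$ are $O(p^*)$, which is the scalar rate. It is then natural to ask whether noncommutativity has any cost at all for the basic operators of the theory. For some inequalities it does: the best constant in the noncommutative Doob inequality has order $(p-1)^{-2}$ as $p\to1$, instead of $(p-1)^{-1}$ \cite{JX}.

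The weak type theory has been much refined since \cite{Pa}, see for instance \cite{CCP,HWWX,Ti}. However, an argument that passes through a weak type inequality and real interpolation cannot be expected to give an exact norm. The classical sharp proofs use special functions of two scalar variables, and the difficulty is to make sense of those functions, with their concavity properties, on noncommuting operators.

\noindent\textbf{3. Martingale transforms.} Bourgain \cite{Bo} showed that $S_p$ is a UMD space, and Pisier and Xu \cite{PX} bounded martingale transforms for noncommutative filtrations. Randrianantoanina \cite{R2} obtained the weak type $(1,1)$ inequality, and with it the order $O(p^*)$. Other approaches are in \cite{PR,JOW}, and symmetric operator spaces have recently been treated in \cite{HS}. Our main result gives the exact constant.

\begin{TheoA}
Let $1<p<\infty$. For every filtration of $(\M,\tau)$, all complex numbers $|\varepsilon_k|\le1$ and every $x\in L_p(\M)$, we have
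$$\Big\|\sum_{k=0}^N\varepsilon_k\,dx_k\Big\|_p\le(p^*-1)\,\|x\|_p.$$
The constant is best possible. In particular, the $\mathrm{UMD}_p$ constant of the Banach space $L_p(\M)$ equals $p^*-1$.
\end{TheoA}

\noindent\textbf{4. The Hilbert transform.} Matsaev \cite{Ma} proved that the imaginary part of a Volterra operator lies in $S_p$ whenever its real part does. The best constant in this theorem is the norm on $S_p$ of the Schur multiplier
$$\mathcal H(x)=\big(i\sgn(j-k)\,x_{jk}\big)_{j,k}.$$
Gohberg and Krein \cite[Chapter III]{GK} showed that it is at least $\cot(\pi/2p^*)$, with equality when $p^*$ is a power of $2$. Equality has since been expected for the remaining exponents. We confirm this.

\begin{TheoB}
For every $1<p<\infty$,
$$\big\|H:L_p(\R;S_p)\to L_p(\R;S_p)\big\|=\big\|\mathcal H:S_p\to S_p\big\|=\cot\Big(\frac{\pi}{2p^*}\Big).$$
The same holds on the circle. Thus the completely bounded norm of the Hilbert transform on $L_p$ equals its norm.
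\end{TheoB}

\noindent\textbf{5. Consequences.} For a finite martingale, let $S_c(x)=(\sum_k|dx_k|^2)^{1/2}$ and $S_r(x)=S_c(x^*)$ be the column and row square functions.

\begin{CorC}
Let $1<p<\infty$.
\begin{itemize}
\item[i)] The following Burkholder-Gundy inequalities hold for $x,y,z\in L_p(\M_N)$, and their constants are best possible:
\begin{align*}
\max\big\{\|S_c(x)\|_p,\|S_r(x)\|_p\big\}&\le(p^*-1)\|x\|_p&&(p\ge2),\\
\|y+z\|_p&\le(p^*-1)\big(\|S_c(y)\|_p+\|S_r(z)\|_p\big)&&(p\le2).
\end{align*}
\item[ii)] The operators $R_1^2-R_2^2$ and $2R_1R_2$ have norm $p^*-1$ on $L_p(\R^2;L_p(\M))$.
\item[iii)] Each $R_j$ has norm $\cot(\pi/2p^*)$ on $L_p(\R^n;S_p)$, for every $n$.
\end{itemize}
\end{CorC}

We also obtain the bound $p^*-1$ for spectral multipliers of Laplace transform type on group von Neumann algebras, see Proposition \ref{Laplace}.

\noindent\textbf{6. Weights instead of projections.} The basic tool for noncommutative weak type inequalities is Cuculescu's construction \cite{Cu}, which produces a projection $q$ with $qxq$ bounded. Whatever is not of the form $qyq$ is then discarded, and this includes the off-diagonal blocks $qy(\1-q)$, whose contribution is comparable to the quantity being estimated. We replace $q$ by two invertible contractions $a,b$. The bound on $qxq$ becomes $\|a^{1/2}xb^{1/2}\|_\infty\le1$, and the cost $\tau(\1-q)$ becomes $-\tau\log a-\tau\log b$. Since determinants are multiplicative, this cost accounts exactly for the off-diagonal blocks. Optimizing over $a$ and $b$ gives a function $U(x,y)$ of two operators which has Burkholder's concavity property.

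Let us record where the ingredients come from.

\textbf{a)} The use of a biconcave function is Burkholder's method \cite{Bu1}. Recovering the sharp $L_p$ inequality by integrating the dilates of a simpler function is a known device, see \cite{BMS,Os}. Leaving the stopping level as a free parameter was suggested to us by the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS}. Our update of the weights is reminiscent of the barrier method of \cite{BSS}. The operator function $U$ appears to be new.

\textbf{b)} Theorem B needs a separate proof. The general relations between the UMD constant of a space and the norm of the Hilbert transform on it are only quadratic, and they cannot be improved \cite{LvN}. We use determinants, in the tradition of Matsaev, together with Hein\"avaara's theorem \cite{He} on two-dimensional subspaces of $S_p$. The new step is an inequality which compares the eigenvalues of $A+iB$ with Hein\"avaara's commutative model of the pair $(A,B)$.

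\textbf{c)} Theorem A holds for all semifinite algebras. We prove Theorem B only for matrix coefficients, because that is the setting of \cite{He}. We do not determine the completely bounded norms of the Riesz projection or of the Beurling transform.

\section{Noncommutative integration}

In this section and the next, $(\N,\tau)$ is a von Neumann algebra with $\tau(\1)<\infty$, and all operators are bounded.

\subsection{Singular values and determinants}

Let $\mu_s(z)$, $0<s<\tau(\1)$, be the generalized singular values of $z\in\N$. We use the following facts from \cite{FK}:
$$\tau\big(\phi(|z|)\big)=\int_0^{\tau(\1)}\phi(\mu_s(z))\,ds$$
for continuous $\phi$, and
$$\mu_s(uzv)\le\|u\|_\infty\mu_s(z)\|v\|_\infty,\qquad\mu_s(z+w)\le\mu_s(z)+\|w\|_\infty.$$
By polar decomposition,
\begin{equation}\label{polar}
\mu\big(a^{1/2}zb^{1/2}\big)=\mu(uzv^*)\qquad\text{whenever }a=u^*u,\ b=v^*v.
\end{equation}
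We also use the multiplicativity of the Fuglede-Kadison determinant \cite{FuK}: for invertible $z$ and $w$, we have $\tau\log|zw|=\tau\log|z|+\tau\log|w|$.

A \emph{weight} will be a pair $(a,b)$ of invertible positive contractions in $\N$. Its \emph{cost} is
$$\Lambda(a,b)=-\tau\log a-\tau\log b\ge0.$$

\begin{lemma}\label{det}
Given a weight $(a,b)$ and $z\in\N$, there is a measurable function $m:(0,\tau(\1))\to[1,\infty)$ such that
$$\mu_s\big(a^{1/2}zb^{1/2}\big)=\frac{\mu_s(z)}{m(s)}\qquad\text{and}\qquad2\int_0^{\tau(\1)}\log m(s)\,ds\le\Lambda(a,b).$$
\end{lemma}

\dem Put $m(s)=\mu_s(z)/\mu_s(a^{1/2}zb^{1/2})$ where $\mu_s(z)>0$, and $m(s)=1$ elsewhere. Since $a$ and $b$ are invertible contractions, $m$ is finite and $m\ge1$. If $z$ is invertible, multiplicativity of the determinant gives $2\int\log m=\Lambda(a,b)$. In general, write $z=u|z|$ with $u$ unitary, which is possible because $\N$ is finite. Apply the previous case to $u(|z|+\delta\1)$. As $\delta\to0$ the singular values converge uniformly, and Fatou's lemma gives the inequality. \fin

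\begin{lemma}\label{super}
If $a_1,a_2,b_1,b_2\in\N$ are positive and $x\in\N$, then
$$\big\|a_1^{1/2}xb_1^{1/2}\big\|_1+\big\|a_2^{1/2}xb_2^{1/2}\big\|_1\le\big\|(a_1+a_2)^{1/2}x(b_1+b_2)^{1/2}\big\|_1.$$
\end{lemma}

\dem Write $a_j^{1/2}=u_j(a_1+a_2)^{1/2}$ and $b_j^{1/2}=(b_1+b_2)^{1/2}v_j$, with $\sum_ju_j^*u_j\le\1$ and $\sum_jv_jv_j^*\le\1$. Let $z$ be the operator on the right hand side, and factor it as $z=z_1z_2$ with $\|z_1\|_2^2=\|z_2\|_2^2=\|z\|_1$. Then
$$\sum_j\|u_jzv_j\|_1\le\Big(\sum_j\|u_jz_1\|_2^2\Big)^{1/2}\Big(\sum_j\|z_2v_j\|_2^2\Big)^{1/2}\le\|z\|_1.$$
\fin

\subsection{Conditional expectations as averages}

The following standard device lets us apply Jensen's inequality to a noncommutative conditional expectation.

\begin{lemma}\label{free}
Let $\tau(\1)<\infty$ and let $\M_0\subset\dots\subset\M_N\subset\M$ be a filtration. There are a trace preserving inclusion of $\M$ in a finite von Neumann algebra $\N$ and unitaries $u_0,\dots,u_{N-1}\in\N$ with the following properties.
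\begin{itemize}
\item[i)] $u_k$ commutes with $\M_k$.
\item[ii)] If $h\in\M$ and $\E_kh=0$, the operators $u_k^jhu_k^{-j}$, $j\in\Z$, are pairwise orthogonal in $L_2(\N)$.
\end{itemize}
\end{lemma}

\dem Put $\N_0=\M$ and form the tracial amalgamated free products \cite{Po}
$$\N_{k+1}=\N_k*_{\M_k}\big(\M_k\bar\otimes L_\infty(\T)\big).$$
Let $\N=\N_N$, and let $u_k$ be the Haar unitary generating the $k$-th copy of $L_\infty(\T)$. Then i) is clear. If $j\neq0$, the operators $h^*,u_k^j,h,u_k^{-j}$ have zero expectation onto $\M_k$ and lie alternately in the two free factors. Hence $\tau(h^*u_k^jhu_k^{-j})=0$, which gives ii). \fin

\section{A Burkholder function for operators}

Given a weight $(a,b)$ and $x,y\in\N$, define
\begin{align*}
B_{a,b}(x,y)={}&\big\|a^{1/2}yb^{1/2}\big\|_2^2-\big\|a^{1/2}xb^{1/2}\big\|_2^2\\
&-4\big\|(\1-a)^{1/2}x(\1-b)^{1/2}\big\|_1+\Lambda(a,b).
\end{align*}
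We call the weight \emph{admissible for $x$} when $\|a^{1/2}xb^{1/2}\|_\infty\le1$. Small multiples of $(\1,\1)$ are admissible, so we may set
$$U(x,y)=\inf\big\{B_{a,b}(x,y)\ \big|\ (a,b)\text{ admissible for }x\big\}.$$
It is immediate that
\begin{equation}\label{inv}
U(0,0)\le0,\qquad U(-x,-y)=U(x,y),\qquad U(uxu^*,uyu^*)=U(x,y)
\end{equation}
for every unitary $u\in\N$.

\begin{remark}
The formula has a scalar origin. Burkholder's weak type function at level $\lambda$ equals $y^2-x^2$ if $|x|+|y|<\lambda$, and $\lambda^2-2\lambda|x|$ otherwise. Use the second expression for $\lambda<m$ and the first for $\lambda>m$, and average over $\lambda\ge1$ against $2\lambda^{-3}d\lambda$. The result is
$$\frac{y^2-x^2}{m^2}-4|x|\Big(1-\frac1m\Big)+2\log m,$$
which is $B_{a,b}(x,y)$ for $a=b=1/m$.
\end{remark}

\subsection{A lower bound}

Fix $0<c<1$ and put $d=1-c$. For $t\ge0$ define
\begin{align*}
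\psi_1(t)&=\begin{cases}t^2&\text{if }t\le c,\\c^2+2c^2\log(t/c)&\text{if }t>c,\end{cases}\\
\psi_2(t)&=\begin{cases}-t^2&\text{if }t\le d,\\-d^2-4(t-d)+2(1-c^2)\log(t/d)&\text{if }t>d.\end{cases}
\end{align*}
These functions are the values of two minimization problems:
\begin{align}
\psi_1(t)&=\min_{m\ge1}\Big\{\frac{t^2}{m^2}+2c^2\log m\Big\},\label{min1}\\
\psi_2(t)&=\min_{m\ge\max(1,t)}\Big\{-\frac{t^2}{m^2}-4t+\frac{4t}m+2(1-c^2)\log m\Big\}.\label{min2}
\end{align}
Indeed, the derivatives of the two expressions with respect to $\log m$ are
$$2\big(c^2-(t/m)^2\big)\qquad\text{and}\qquad2\big((1-t/m)^2-c^2\big).$$
Both increase with $m$, the second one on the range $m\ge t$. The minima are therefore attained at $m=\max(1,t/c)$ and $m=\max(1,t/d)$ respectively.

\begin{lemma}\label{lower}
For all $x,y\in\N$, we have $U(x,y)\ge\tau\big(\psi_1(|y|)\big)+\tau\big(\psi_2(|x|)\big)$.
\end{lemma}

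\dem Let $(a,b)$ be admissible for $x$ and put $k=a^{1/2}xb^{1/2}$. By Lemma \ref{super},
$$\big\|(\1-a)^{1/2}x(\1-b)^{1/2}\big\|_1\le\|x\|_1-\|k\|_1.$$
Splitting the cost in two parts, we obtain $B_{a,b}(x,y)\ge\mathrm I+\mathrm{II}$, where
\begin{align*}
\mathrm I&=\big\|a^{1/2}yb^{1/2}\big\|_2^2+c^2\Lambda(a,b),\\
\mathrm{II}&=-\|k\|_2^2-4\|x\|_1+4\|k\|_1+(1-c^2)\Lambda(a,b).
\end{align*}
Let $m_1$ be given by Lemma \ref{det} for $z=y$. By \eqref{min1},
$$\mathrm I\ge\int\Big(\frac{\mu_s(y)^2}{m_1(s)^2}+2c^2\log m_1(s)\Big)ds\ge\int\psi_1(\mu_s(y))\,ds.$$
Let $m_2$ be given by Lemma \ref{det} for $z=x$. Admissibility means that $m_2(s)\ge\mu_s(x)$. Hence \eqref{min2} applies, and
\begin{align*}
\mathrm{II}&\ge\int\Big(-\frac{\mu_s(x)^2}{m_2(s)^2}-4\mu_s(x)+\frac{4\mu_s(x)}{m_2(s)}+2(1-c^2)\log m_2(s)\Big)ds\\
&\ge\int\psi_2(\mu_s(x))\,ds.
\end{align*}
\fin

In particular, $U$ is finite everywhere.

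\subsection{Updating the weight}

When $x$ is perturbed, an admissible weight may cease to be admissible. The key point is that admissibility can be restored with an error of third order.

\begin{lemma}\label{update}
Let $(a,b)$ be any weight, let $x,y\in\N$ and put $k=a^{1/2}xb^{1/2}$. Then
$$U(x,y)\le B_{a,b}(x,y)+\frac23\,\tau\big((|k|-\1)_+^3\big).$$
\end{lemma}

\dem Let $\phi(t)=1/\max(1,t)$, and put $\alpha=\phi(|k^*|)$ and $\beta=\phi(|k|)$. These are invertible positive contractions. Define a new weight by
$$a'=a^{1/2}\alpha\,a^{1/2}\le a,\qquad b'=b^{1/2}\beta\,b^{1/2}\le b.$$
We compare the four terms of $B_{a',b'}(x,y)$ with those of $B_{a,b}(x,y)$. We use \eqref{polar} and the identity $f(|k^*|)k=kf(|k|)$, valid for continuous $f$.

First, since $\alpha$ and $\beta$ are contractions,
$$\big\|a'^{1/2}yb'^{1/2}\big\|_2=\big\|\alpha^{1/2}a^{1/2}yb^{1/2}\beta^{1/2}\big\|_2\le\big\|a^{1/2}yb^{1/2}\big\|_2.$$

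Second, $a'^{1/2}xb'^{1/2}$ has the same singular values as $\alpha^{1/2}k\beta^{1/2}=k\beta$, whose modulus is $\min(|k|,\1)$. Thus $(a',b')$ is admissible for $x$, and
$$\|k\|_2^2-\big\|a'^{1/2}xb'^{1/2}\big\|_2^2=\tau\big((|k|^2-\1)_+\big).$$

Third, $(a-a')^{1/2}x(b-b')^{1/2}$ has the same singular values as
$$(\1-\alpha)^{1/2}k(\1-\beta)^{1/2}=k(\1-\beta),$$
whose modulus is $(|k|-\1)_+$. Since $\1-a'=(\1-a)+(a-a')$, and likewise for $b$, Lemma \ref{super} gives
$$\big\|(\1-a')^{1/2}x(\1-b')^{1/2}\big\|_1\ge\big\|(\1-a)^{1/2}x(\1-b)^{1/2}\big\|_1+\tau\big((|k|-\1)_+\big).$$

Fourth, by multiplicativity of the determinant,
$$\Lambda(a',b')-\Lambda(a,b)=-\tau\log\alpha-\tau\log\beta=2\,\tau\big(\log^+|k|\big).$$

Adding up, we find $B_{a',b'}(x,y)\le B_{a,b}(x,y)+\tau(\omega(|k|))$, where $\omega=0$ on $[0,1]$ and
$$\omega(t)=(t^2-1)-4(t-1)+2\log t\qquad(t\ge1).$$
Since $\omega(1)=0$ and $\omega'(t)=2(t-1)^2/t$, we have $\omega(t)\le\frac23(t-1)^3$ for $t\ge1$. \fin

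\subsection{Concavity}

\begin{proposition}\label{concave}
Let $x,y\in\N$ and $|\varepsilon|\le1$, and put $F(h)=U(x+h,y+\varepsilon h)$ for $h\in\N$.
\begin{itemize}
\item[i)] $F(g+h)+F(g-h)\le2F(g)$ for all $g,h\in\N$.
\item[ii)] If $\|h_n\|_3\to0$, then $\limsup_nF(h_n)\le F(0)$.
\end{itemize}
\end{proposition}

\dem Let $(a,b)$ be admissible for $x$. Then
$$\mu_s\big(a^{1/2}(x+h)b^{1/2}\big)\le1+\mu_s(h),$$
so Lemma \ref{update} yields
\begin{equation}\label{cubic}
F(h)\le B_{a,b}(x+h,y+\varepsilon h)+\tfrac23\|h\|_3^3.
\end{equation}
As the trace is finite, the right hand side tends to $B_{a,b}(x,y)$ when $\|h\|_3\to0$. Taking the infimum over $(a,b)$ proves ii).

The function $h\mapsto B_{a,b}(x+h,y+\varepsilon h)$ is concave. Indeed, its first two terms add up to a real affine function plus
$$(|\varepsilon|^2-1)\big\|a^{1/2}hb^{1/2}\big\|_2^2,$$
and its third term is minus a convex function. Apply \eqref{cubic} to $h$ and $-h$, add, and take the infimum over $(a,b)$. We get $F(h)+F(-h)\le2F(0)+\frac43\|h\|_3^3$. Since $(x,y)$ was arbitrary, the same holds around any point:
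$$F(g+h)+F(g-h)-2F(g)\le\tfrac43\|h\|_3^3.$$
To remove the error, put $F_j=F(g+jh/n)$ for $|j|\le n$. Then
$$F_n+F_{-n}-2F_0=\sum_{|j|<n}(n-|j|)\big(F_{j+1}+F_{j-1}-2F_j\big)\le n^2\cdot\frac43\frac{\|h\|_3^3}{n^3}.$$
Letting $n\to\infty$ gives i). \fin

\section{Estimates for martingale transforms}

We now prove Theorem A. The case $p=2$ follows from orthogonality. The adjoint of $T_\varepsilon$ is $T_{\bar\varepsilon}$, so by duality we may assume that $1<p<2$.

Choose projections $e\in\M_0$ of finite trace increasing to $\1$. Then $exe\to x$ in $L_p(\M)$, and the $\E_k$ restrict to the conditional expectations of the filtration $(e\M_ke)_k$ of $e\M e$. As $T_\varepsilon$ is a finite sum of bounded maps, we may assume by approximation that $\tau(\1)<\infty$ and that $x\in\M$ is bounded. Replacing $x$ by $\E_Nx$, we may also assume that $x\in\M_N$.

\subsection{An inequality at a fixed level}

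\begin{proposition}\label{level}
Let $y=T_\varepsilon x$ with $|\varepsilon_k|\le1$. For every $0<c<1$,
$$\tau\big(\psi_1(|y|)\big)+\tau\big(\psi_2(|x|)\big)\le0.$$
\end{proposition}

\dem Let $\N$ and $u_k$ be given by Lemma \ref{free}, and let $U$ be the function of Section 2 for the algebra $\N$. Put $x_k=\E_kx$ and $y_k=\E_ky$. By Lemma \ref{lower}, it suffices to show that $U(x_N,y_N)\le0$.

By \eqref{inv} and Proposition \ref{concave} i),
$$2U(x_0,y_0)=U(x_0,\varepsilon_0x_0)+U(-x_0,-\varepsilon_0x_0)\le2U(0,0)\le0.$$
Now fix $1\le k\le N$ and set
$$F(h)=U(x_{k-1}+h,\,y_{k-1}+\varepsilon_kh),\qquad h_j=u_{k-1}^j\,dx_k\,u_{k-1}^{-j}.$$
The unitary $u_{k-1}$ commutes with $x_{k-1}$ and $y_{k-1}$. Hence \eqref{inv} gives $F(h_j)=U(x_k,y_k)$ for every $j$. Iterating Proposition \ref{concave} i), we obtain
$$U(x_k,y_k)=2^{-n}\sum_{j=1}^{2^n}F(h_j)\le F(g_n),\qquad\text{where }g_n=2^{-n}\sum_{j=1}^{2^n}h_j.$$
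The $h_j$ are pairwise orthogonal because $\E_{k-1}(dx_k)=0$. Therefore
$$\|g_n\|_3^3\le\|g_n\|_\infty\|g_n\|_2^2\le2^{-n}\|dx_k\|_\infty\|dx_k\|_2^2\longrightarrow0.$$
By Proposition \ref{concave} ii), $U(x_k,y_k)\le F(0)=U(x_{k-1},y_{k-1})$. The assertion follows by induction. \fin

\subsection{Conclusion}

Take $c=1/p$, so that $d=(p-1)/p$. Apply Proposition \ref{level} to $x/t$, multiply by $t^{p-1}$ and integrate over $t>0$. Both $\psi_j(u)$ are $O(u^2)$ at $0$ and $O(u)$ at infinity, so the integrals converge absolutely. We get
\begin{equation}\label{integrated}
C_1\|y\|_p^p+C_2\|x\|_p^p\le0,
\end{equation}
where
$$C_j=\int_0^\infty\psi_j(u)\,u^{-p-1}du=\frac1p\int_0^\infty\psi_j'(u)\,u^{-p}du.$$
For the first constant,
$$pC_1=\frac{2c^{2-p}}{2-p}+\frac{2c^{2-p}}p=\frac{4c^{-p}}{p^3(2-p)}.$$
For the second one we use $1-c^2=d(p+1)/p$ and find
\begin{align*}
pC_2&=-\frac{2d^{2-p}}{2-p}-\frac{4d^{1-p}}{p-1}+\frac{2(1-c^2)d^{-p}}p\\
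&=d^{1-p}\Big(-\frac{2(p-1)}{p(2-p)}-\frac4{p-1}+\frac{2(p+1)}{p^2}\Big)\\
&=-\frac{4d^{1-p}}{p^2(2-p)(p-1)}=-\frac{4d^{-p}}{p^3(2-p)}.
\end{align*}
Thus \eqref{integrated} reads
$$\|y\|_p\le\frac cd\,\|x\|_p=\frac1{p-1}\,\|x\|_p=(p^*-1)\|x\|_p.$$

The constant is already best possible for commutative algebras \cite{Bu1}. Finally, a classical martingale with values in $L_p(\M)$ is a martingale for a filtration of the form $L_\infty(\Omega,\Sigma_k)\bar\otimes\M$. Hence the $\mathrm{UMD}_p$ constant of $L_p(\M)$ is at most $p^*-1$, and it is at least the scalar one. This completes the proof of Theorem A. \fin

\begin{remark}
Letting $c\to1$ in Proposition \ref{level} gives
$$\tau\big(\min(|y|^2,\1)+2\log^+|y|\big)\le4\|x\|_1.$$
By homogeneity, this contains the weak type inequality of \cite{R2} in the explicit form $\lambda\,\tau\{|T_\varepsilon x|>\lambda\}\le2\sqrt e\,\|x\|_1$. We do not claim that this constant is sharp.
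\end{remark}

\section{Estimates for the Hilbert transform}

We turn to Theorem B. The lower bounds are in \cite{Pi} and \cite[Chapter III]{GK}. By duality we may again assume that $1<p<2$, so that $\cot(\pi/2p^*)=\tan(\pi/2p)$.

\subsection{Two auxiliary results}

Define $G:\C\to\R$ by
$$G(-z)=G(z),\qquad G(re^{i\theta})=r^p\cos p\theta\quad\text{for }|\theta|\le\pi/2.$$
We use the following two results from \cite{Pi} and \cite{He}.

\begin{Pich}
There is a constant $\beta_p>0$ such that, for all $a,b\in\R$,
$$|b|^p\le\tan^p\Big(\frac\pi{2p}\Big)|a|^p-\beta_p\,G(a+ib).$$
\end{Pich}

\begin{Hein}
Given Hermitian matrices $A,B$ of the same size, there are real functions $f,g\in L_p[0,1]$ such that
$$\tr|sA+tB|^p=\int_0^1|sf+tg|^p\qquad\text{for all }s,t\in\R.$$
\end{Hein}

With $\kappa_p=\pi/(p\sin(\pi p/2))$, we have
\begin{equation}\label{rep}
\kappa_p\,G(z)=\int_0^\infty\log\Big|1+\frac{z^2}{t^2}\Big|\,t^{p-1}dt.
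\end{equation}
This is elementary for $z>0$. It extends to the right half-plane by analytic continuation, and then to all $z$ by continuity and evenness. The integral of the absolute value is $O(|z|^p)$. For a matrix $V$ with eigenvalues $\lambda_j$, counted with multiplicity, we set
\begin{equation}\label{GV}
\mathcal G(V)=\sum_jG(\lambda_j)=\frac1{\kappa_p}\int_0^\infty\log\Big|\det\Big(\1+\frac{V^2}{t^2}\Big)\Big|\,t^{p-1}dt.
\end{equation}

\subsection{Eigenvalues and the commutative model}

Hein\"avaara's theorem only concerns real combinations of $A$ and $B$. The next lemma relates these to the complex combination $A+iB$. Let $d\nu(s)=ds/\pi(1+s^2)$.

\begin{lemma}\label{jensen}
For Hermitian $n\times n$ matrices $A$ and $B$,
$$\mathcal G(A+iB)\le\tr|A|^p+\cos\Big(\frac{\pi p}2\Big)\int_\R\big(\tr|B+sA|^p-\tr|sA|^p\big)\,d\nu(s),$$
with equality when $n=1$.
\end{lemma}

\dem Put $V=A+iB$. For $t>0$ consider the polynomials in $s$
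$$P_t(s)=\det\Big(\1-\frac{(B+sA)^2}{t^2}\Big),\qquad Q_t(s)=\det\Big(\1-\frac{s^2A^2}{t^2}\Big).$$
We ignore the finitely many $t$ for which $P_t(0)=0$. Since $B-iA=-iV$, we have $P_t(-i)=\det(\1+V^2/t^2)$ and $Q_t(-i)=\det(\1+A^2/t^2)$.

Any nonzero polynomial $P$ satisfies Jensen's inequality
$$\log|P(-i)|\le\int_\R\log|P(s)|\,d\nu(s),$$
with equality if all its roots are real. The roots of $Q_t$ are real, and so are those of $P_t$ when $n=1$. Therefore
\begin{equation}\label{J}
\log|P_t(-i)|-\log|Q_t(-i)|\le\int_\R\log\Big|\frac{P_t(s)}{Q_t(s)}\Big|\,d\nu(s),
\end{equation}
with equality for $n=1$. Integrate \eqref{J} against $\kappa_p^{-1}t^{p-1}dt$. By \eqref{GV}, the left hand side becomes $\mathcal G(V)-\tr|A|^p$. For real $s$, the identity $G(i\xi)=\cos(\pi p/2)|\xi|^p$ gives
$$\frac1{\kappa_p}\int_0^\infty\log|P_t(s)|\,t^{p-1}dt=\cos\Big(\frac{\pi p}2\Big)\tr|B+sA|^p,$$
and similarly for $Q_t$. The lemma follows once we justify exchanging the integrals.

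Fix $p/2<\gamma<1$. We claim that for $0\le\eta\le\xi$,
\begin{equation}\label{holder}
\int_0^\infty\Big|\log\Big|\frac{t^2-\xi^2}{t^2-\eta^2}\Big|\Big|\,t^{p-1}dt\le C\,\xi^{p-\gamma}(\xi-\eta)^\gamma.
\end{equation}
By homogeneity we may take $\xi=1$. If $\eta<1/2$, the claim follows from the absolute convergence in \eqref{rep}. If $\eta\ge1/2$, the inequality $\log(1+u)\le Cu^\gamma$ bounds the logarithm by
$$C(1-\eta)^\gamma\big(|t^2-1|^{-\gamma}+|t^2-\eta^2|^{-\gamma}\big).$$
The last factor is integrable against $t^{p-1}dt$, uniformly in $\eta$, because $\gamma<1$ and $2\gamma>p$. This proves \eqref{holder}.

The ordered singular values of $B+sA$ and $sA$ differ by at most $\|B\|_\infty$. Hence \eqref{holder} gives
$$\int_0^\infty\Big|\log\Big|\frac{P_t(s)}{Q_t(s)}\Big|\Big|\,t^{p-1}dt\le C_{A,B}\,(1+|s|)^{p-\gamma}.$$
Since $p-\gamma<1$, the right hand side is $\nu$-integrable and Fubini's theorem applies. \fin

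\begin{proposition}\label{matrixP}
For Hermitian matrices $A$ and $B$ of the same size,
$$\tr|B|^p\le\tan^p\Big(\frac\pi{2p}\Big)\tr|A|^p-\beta_p\,\mathcal G(A+iB).$$
\end{proposition}

\dem Let $f,g$ be given by Hein\"avaara's theorem. Apply Lemma \ref{jensen} to $(A,B)$, and then its equality case to the scalars $(f(u),g(u))$:
\begin{align*}
\mathcal G(A+iB)&\le\int_0^1\Big(|f|^p+\cos\Big(\frac{\pi p}2\Big)\int_\R\big(|g+sf|^p-|sf|^p\big)\,d\nu(s)\Big)du\\
&=\int_0^1G(f+ig)\,du.
\end{align*}
Fubini's theorem is justified by the bound
$$\big||g+sf|^p-|sf|^p\big|\le C(|f|^p+|g|^p)(1+|s|)^{p-1}.$$
Now integrate Pichorides' inequality for $(f,g)$, and use that $\int|f|^p=\tr|A|^p$ and $\int|g|^p=\tr|B|^p$. \fin

\subsection{Conclusion}

Let $f$ be a trigonometric polynomial with Hermitian matrix values. Then $V=f+iHf$ extends to a polynomial on the disc, and $V(0)=\widehat f(0)$ is Hermitian. For each $t>0$, the function $\log|\det(\1+V(z)^2/t^2)|$ is subharmonic. Thus \eqref{GV} gives
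$$\int_\T\mathcal G(V)\ge\mathcal G(V(0))=\tr|\widehat f(0)|^p\ge0,$$
where $\T$ carries its normalized measure. Integrating Proposition \ref{matrixP} with $A=f$ and $B=Hf$, we obtain
$$\|Hf\|_p\le\tan\Big(\frac\pi{2p}\Big)\|f\|_p.$$
For a general matrix-valued $f$ we apply this to $\left(\begin{smallmatrix}0&f\\f^*&0\end{smallmatrix}\right)$, since $H$ commutes with taking adjoints. Density gives the bound on $L_p(\T;S_p)$. It passes to the line by the usual dilation argument, which is valid in any Banach space \cite[Chapter 5]{HNVW}.

For the Schur multiplier, let $x$ be a finite matrix, and let $A$ be the Hermitian block matrix with $2\times2$ entries
$$A_{jk}=\begin{pmatrix}0&x_{jk}\\\overline{x_{kj}}&0\end{pmatrix}.$$
Put $B_{jk}=i\sgn(j-k)A_{jk}$. Then $B$ is Hermitian, $\tr|A|^p=2\|x\|_p^p$ and $\tr|B|^p=2\|\mathcal H(x)\|_p^p$. The matrix $A+iB$ is block upper triangular with Hermitian diagonal blocks. Its eigenvalues are real, so $\mathcal G(A+iB)\ge0$. Proposition \ref{matrixP} gives $\|\mathcal H(x)\|_p\le\tan(\pi/2p)\|x\|_p$. This completes the proof of Theorem B. \fin

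\section{Square functions and singular integrals}

\subsection{Proof of Corollary C}

i) Let $\mathbb E$ denote the average over all choices of signs $\varepsilon_k=\pm1$, so that $S_c(x)^2=\mathbb E|T_\varepsilon x|^2$. If $p\ge2$, the triangle inequality in $L_{p/2}(\M)$ and Theorem A give
$$\|S_c(x)\|_p^2\le\mathbb E\|T_\varepsilon x\|_p^2\le(p^*-1)^2\|x\|_p^2.$$
If $p\le2$, we use $y=T_\varepsilon T_\varepsilon y$ and the operator concavity of $t^{p/2}$:
$$\|y\|_p^p\le(p^*-1)^p\,\mathbb E\,\tau\big(|T_\varepsilon y|^p\big)\le(p^*-1)^p\|S_c(y)\|_p^p.$$
The row estimates follow by taking adjoints, and the triangle inequality gives the bound for $y+z$. Both constants are best possible in the commutative case \cite{Bu2}.

ii) Geiss, Montgomery-Smith and Saksman \cite{GMS} proved that, for every Banach space $X$, the norms of $R_1^2-R_2^2$ and $2R_1R_2$ on $L_p(\R^2;X)$ equal the $\mathrm{UMD}_p$ constant of $X$. Theorem A computes this constant for $X=L_p(\M)$.

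iii) If $\sigma$ is the surface measure on the unit sphere, then
$$\frac{\xi_j}{|\xi|}\int|\theta_j|\,d\sigma(\theta)=\int\theta_j\sgn\langle\theta,\xi\rangle\,d\sigma(\theta).$$
Hence $R_j$ is an absolutely convex combination of directional Hilbert transforms. By Fubini's theorem and Theorem B, each of them has norm $\cot(\pi/2p^*)$ on $L_p(\R^n;S_p)$. The lower bound holds already for scalar functions \cite{IM}. \fin

\subsection{Spectral multipliers}

Because Theorem A allows noncommutative filtrations, it also applies when there is no underlying Euclidean space. Let $\tau(\1)<\infty$ and let $P_t=e^{-tL}$ be a semigroup on $\M$, with $L\ge0$ self-adjoint on $L_2(\M)$. We say that it has \emph{Rota dilations} if for each $h>0$ there are a trace preserving inclusion of $\M$ in a finite algebra and a decreasing sequence $(\mathsf F_k)_{k\ge0}$ of trace preserving conditional expectations on that algebra such that
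$$\E_\M\mathsf F_kx=P_{kh}x\qquad\text{for all }x\in\M,\ k\ge0.$$
By \cite{AD,Ri}, this holds for the semigroup $\lambda(g)\mapsto e^{-t\psi(g)}\lambda(g)$ on the von Neumann algebra of a discrete group, whenever $\psi$ is a real conditionally negative length.

\begin{proposition}\label{Laplace}
Assume that $(P_t)$ has Rota dilations. Let $\phi:\R_+\to\C$ be measurable with $|\phi|\le1$, and put $m(s)=s\int_0^\infty\phi(t)e^{-ts}dt$. Then
$$\|m(L)x\|_p\le(p^*-1)\|x\|_p\qquad\text{for all }x\in\M,\ 1<p<\infty.$$
\end{proposition}

\dem Suppose first that $\phi$ has compact support and equals $\phi_k$ on $[kh,(k+1)h)$. Then
$$m(L)x=\sum_k\phi_k\big(P_{kh}-P_{(k+1)h}\big)x=\E_\M\sum_k\phi_k(\mathsf F_k-\mathsf F_{k+1})x.$$
Read in reverse order, the last sum is a martingale transform, so Theorem A applies. A general $\phi$ is an almost everywhere limit of such step functions bounded by $1$. The corresponding operators converge strongly on $L_2(\M)$ by the spectral theorem, and the $L_p$ bound passes to the limit. \fin

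\begin{remark}
The Beurling transform is $R_2^2-R_1^2+2iR_1R_2$. By Corollary C ii), its norm on $L_p(\R^2;L_p(\M))$ is at most $2(p^*-1)$, and the scalar case shows that it is at least $p^*-1$. The Riesz projection is a complex combination of the identity and $H$, so Hein\"avaara's theorem does not apply to it directly.

\noindent\textbf{Problem.} Do the Beurling transform and the Riesz projection have completely bounded norms $p^*-1$ and $1/\sin(\pi/p)$ on $L_p$?
\end{remark}

\end{document}
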